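\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}

\title{Curves on Mukai varieties of genus ten and twelve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Canonical curves, vector bundles, Fano varieties, K3 surfaces}
\subjclass[2020]{Primary: 14H60; Secondary: 14H51, 14J45, 14J28}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\begin{abstract}
We determine the smooth curves of genus $10$ that are linear sections of the $G_2$-variety, and those of genus $12$ that are linear sections of a smooth prime Fano threefold. They are the Brill--Noether general curves that carry a semistable bundle of rank $2$, respectively $3$, with canonical determinant and seven sections. The embedding is unique, and the result holds in every characteristic. We deduce a linear section theorem for K3 surfaces of these genera.
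\end{abstract}
\maketitle

\section{Introduction}
Mukai proved that a smooth curve of genus $7$, $8$ or $9$ is a linear section of the homogeneous variety of that genus exactly when it has no $g^1_4$, $g^2_7$ or $g^1_5$ respectively \cite{Mu4,Mu3,Mu5}. His list of varieties has two more entries, the $G_2$-variety in genus $10$ and the threefolds of degree $22$ in genus $12$. In these genera the closure $\mathcal K_g\subset\mathcal M_g$ of the locus of curve sections of primitively polarized K3 surfaces is a proper subvariety. Its general member is a linear section \cite{Mu1,Mu2}, and the problem is to decide which individual curves are.

Cukierman and Ulmer \cite{CU} identified $\mathcal K_{10}$ with the locus where the Wahl map is not surjective. Farkas and Popa \cite[thm 1.7]{FP}, building on \cite{Vo}, identified it with the divisorial part of the locus of curves that carry a semistable rank $2$ bundle with canonical determinant and seven sections. In genus $12$, Mukai announced in a lecture \cite{Mu6} that a curve of $\mathcal K_{12}$ outside four special loci is a linear section in a unique way. We do not know of a written proof. In this paper we give, in both genera, a criterion that refers only to the curve and holds over an algebraically closed field $k$ of any characteristic.

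Let $(g,r,s)$ be $(10,2,5)$ or $(12,3,4)$, and let $V$ be a vector space of dimension $7$. A trivector $\omega\in\wedge^3V$ is \emph{nondegenerate} if in some basis
\begin{equation}\label{omega}
\omega=e_{123}+e_{456}+e_{147}+e_{257}+e_{367}.
\end{equation}
For such an $\omega$, the \emph{Mukai variety} of genus $10$ is
$$X_\omega=\{U\in G(2,V^*):\ \omega(U,U,\cdot)=0\}.$$
For a $3$-dimensional subspace $N\subset\wedge^2V$, the scheme
$$X_N=\{U\in G(3,V^*):\ \sigma|_U=0\text{ for all }\sigma\in N\}$$
is a \emph{Mukai variety} of genus $12$ if it is smooth of dimension $3$. By a \emph{linear section} we always mean a smooth complete intersection of divisors in the Pl\"ucker class $H$.

A smooth curve $C$ of genus $g$ is \emph{Brill--Noether general} if $h^0(L)h^1(L)\le g$ for every line bundle $L$. For $g=10$ this says that $C$ has no $g^1_5$ or $g^2_8$, and for $g=12$ that it has no $g^1_6$, $g^2_9$ or $g^3_{11}$. No condition is put on the Petri maps. A \emph{Mukai bundle} on $C$ is a semistable bundle $E$ of rank $r$ with $\det E=K_C$ and $h^0(E)\ge7$. We prove

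\begin{thm}\label{main}
A smooth curve of genus $10$ or $12$ is a linear section of a Mukai variety if and only if it is Brill--Noether general and carries a Mukai bundle. This bundle is then unique, and every isomorphism between two such linear sections extends to the Mukai varieties.
\end{thm}

In genus $10$ the condition can be tested on a single projective model.

\begin{cor}\label{quadric}
Let $C$ be a Brill--Noether general curve of genus $10$ and let $A$ be any $g^1_6$ on $C$. Then $C$ is a linear section of $X_\omega$ if and only if its image in $\PP^4$ under $|K_C-A|$ lies on a quadric.
\end{cor}

The existence of a Mukai bundle is a closed condition. This gives

\begin{cor}\label{locus}
Let $C$ be a Brill--Noether general complex curve of genus $g\in\{10,12\}$. Then $C$ is a linear section of a Mukai variety if and only if $[C]\in\mathcal K_g$, and in that case $C$ lies on a smooth K3 surface. If $g=10$, or if $C$ is Petri general, this happens if and only if the Wahl map of $C$ is not surjective.
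\end{cor}

We also obtain the corresponding statement for surfaces.

\begin{thm}\label{K3}
A polarized K3 surface $(S,H)$ of genus $10$ or $12$, in any characteristic, is a linear section of a Mukai variety if and only if $|H|$ contains a smooth Brill--Noether general curve.
\end{thm}

Bayer, Kuznetsov and Macr\`i \cite{BKM} treat K3 surfaces with Picard group $\mathbb ZH$ in characteristic zero. They list as open the extension, announced by Mukai, to Brill--Noether general K3 surfaces. In characteristic zero the smooth curve sections of such a surface are Brill--Noether general \cite{Sh}, so Theorem \ref{K3} applies to it. In positive characteristic Kanemitsu and Tanaka \cite{KT} proved the linear section theorem for prime Fano threefolds, and note that their method does not cover K3 surfaces.

As in Mukai's papers, we map the curve to a Grassmannian and study the decomposable vectors in the kernel of $\wedge^rH^0(E)\to H^0(K_C)$. The main point is the following.

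\begin{prop}\label{rational}
Let $E$ be a Mukai bundle on a Brill--Noether general curve. The set $T$ of subspaces $W\in G(r,H^0(E))$ such that $\wedge^rW$ maps to zero in $H^0(K_C)$ contains no rational curve.
\end{prop}

We show that a degenerate trivector, or a net with singular $X_N$, would produce such a curve. Transversality in genus $10$ and the uniqueness of the bundle then follow from congruences for degrees of vector bundles.

In section 2 we collect the properties of Mukai varieties that we need, including a smoothness criterion for $X_N$. In section 3 we study Mukai bundles and prove Proposition \ref{rational}. In section 4 we construct the embedding. Section 5 contains the converse and the uniqueness. The last section deals with K3 surfaces.

\section{The Mukai varieties}
On $G(r,V^*)$ we have the universal sequence
$$0\longrightarrow M\longrightarrow V\otimes\OO\longrightarrow E\longrightarrow0,$$
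with fibers $U^\perp$ and $U^*$ at $U$. We use the same letters for pullbacks of these bundles. The schemes $X_\omega$ and $X_N$ are zero schemes of sections of $M(1)$ and $N^*\otimes\wedge^2E$ respectively. A subspace $W\in G(r,V)$ gives a section $\det W$ of $\OO(1)$, up to a scalar. For $f\in V^*$ we denote by $\iota_f\omega\in\wedge^2V$ the contraction. Projective spaces parameterize lines.

\begin{lemm}\label{smooth10}
If $\omega$ is nondegenerate, then $\iota_f\omega$ has rank at least $4$ for all $f\ne0$, and $X_\omega$ is smooth of dimension $5$.
\end{lemm}
\begin{proof}
The torus of matrices $\operatorname{diag}(t_1,t_2,t_3,t_1^{-1},t_2^{-1},t_3^{-1},1)$ with $t_1t_2t_3=1$ fixes \eqref{omega} and has seven distinct weights. So if the closed set of $[f]$ with $\operatorname{rk}\iota_f\omega\le2$ is nonempty, it contains a coordinate point. But the seven coordinate contractions have rank $4$ or $6$.

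At a point $U=\langle u_1,u_2\rangle$ of $X_\omega$ the differential of the defining section is
$$(a,b)\mapsto\omega(a,u_2,\cdot)+\omega(u_1,b,\cdot)\in U^\perp.$$
If it is not onto, some $u_3\notin U$ satisfies $\omega(u_1,u_3,\cdot)=\omega(u_2,u_3,\cdot)=0$. The three bivectors $\iota_{u_i}\omega$ then lie in the exterior square of the $4$-dimensional space $\langle u_1,u_2,u_3\rangle^\perp$. Some nontrivial combination of them has rank at most $2$, a contradiction.
\end{proof}

\begin{lemm}\label{invariants}
Let $X$ be a Mukai variety of dimension $n$. Then $X$ is connected, $K_X=-(n-2)H$, $H^n=2g-2$, $h^0(\OO_X(1))\ge14$ and $c_r(E)\ne0$. Every divisor on $X$ is numerically an integer multiple of $H$. A surface cut out by $n-2$ members of $|H|$ has $\chi(\OO)=2$.
\end{lemm}
\begin{proof}
In characteristic zero $X$ is the $G_2$-variety or a prime Fano threefold of genus $12$, and these facts are standard \cite{Mu1,Mu2,BKM}. In particular $b_2=1$, and $c_r(E)H^{n-r}$ equals $6$ or $2$ respectively. In positive characteristic we lift $\omega$ or $N$ to the Witt vectors. The defining section is transversal, so we get a smooth projective family. The canonical class is given by adjunction, the Betti numbers, intersection numbers and Hilbert polynomial are constant, and $h^0$ is upper semicontinuous. Thus a divisor is numerically $aH$ with $a\in\mathbb Q$. Since $a^n(2g-2)$ is an integer, so is $a$.
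\end{proof}

We shall use the following fact several times. Let $Q$ be a globally generated torsion free sheaf of rank $\rho$ on a regular projective variety. Then
\begin{equation}\label{trivial}
\text{either $Q$ is trivial, or $c_1(Q)$ is a nonzero effective class.}
\end{equation}
Indeed, choose an injection $\OO^\rho\to Q$. If its determinant does not vanish along a divisor, then $\OO^\rho\to Q^{**}$ is an isomorphism.

The next lemma is a version of the Schubert avoidance used in \cite{BKM,KT}.

\begin{lemm}\label{schubert}
For every $W\in G(r,V)$ the section $\det W$ is nonzero on the Mukai variety $X$.
\end{lemm}
\begin{proof}
A trivial quotient of $E$ would split off, which is impossible as $c_r(E)\ne0$. By \eqref{trivial} and Lemma \ref{invariants}, every subsheaf of $E$ of rank less than $r$ therefore has degree at most $0$. If it is globally generated, it is trivial.

Assume that $\det W=0$ on $X$. Then $W$ generates a trivial subsheaf of rank less than $r$, so some nonzero $v\in W$ vanishes on $X$. Hence $X\subset G(r,v^\perp)$. This Grassmannian has conormal bundle $E^*$, so $E^*(1)=\wedge^{r-1}E$ is a subbundle of the conormal bundle of $X$ twisted by $\OO(1)$.

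For $g=10$ the twisted conormal bundle is $M^*$. The quotient $M^*/E$ is globally generated with $c_1=0$, so it is trivial of rank $3$. Then three independent vectors of $V$ vanish on $X$, and the fivefold $X$ lies in a $G(2,4)$, which is absurd.

For $g=12$ the twisted conormal bundle is $E^{\oplus3}$, so we get a nonzero map $\wedge^2E\to E$. It is not injective, since $c_1(\wedge^2E)=2H$. Its image is therefore trivial. But a surjection $E^*(1)\to\OO$ gives a subsheaf $\OO(1)\subset E$, a contradiction.
\end{proof}

We turn to nets of alternating forms of constant rank.

\begin{lemm}\label{slope}
Let $\mathcal V$ be a bundle of rank $2m+1$ on a smooth projective curve. Let $\mathcal N\subset\wedge^2\mathcal V$ be a subbundle of rank $3$ all of whose nonzero vectors have rank $2m$. Then
$$(2m+1)\deg\mathcal N=6\deg\mathcal V.$$
\end{lemm}
\begin{proof}
The kernel of an alternating matrix of corank one is spanned by its vector of Pfaffians. On the threefold $\PP(\mathcal N)$ we therefore have an exact sequence
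\begin{equation}\label{pfaff}
0\to\OO(-m-1)\otimes\det\mathcal V^*\to\mathcal V^*(-1)\to\mathcal V\to\OO(m)\otimes\det\mathcal V\to0.
\end{equation}
Put $h=c_1(\OO(1))$ and $v=c_1(\mathcal V)$, so that $v^2=0$. The degree $3$ part of the Chern character gives
\begin{align*}
0&=((m+1)h+v)^3-(2m+1)h^3-3h^2v+(mh+v)^3\\
&=m(m+1)\bigl((2m+1)h^3+6h^2v\bigr).
\end{align*}
Finally $h^3=-\deg\mathcal N$ and $h^2v=\deg\mathcal V$.
\end{proof}

\begin{lemm}\label{injective}
Let $N\subset\wedge^2V$ be a net whose nonzero elements have rank $6$. Then the wedge product $N\otimes V\to\wedge^3V$ is injective.
\end{lemm}
\begin{proof}
On the plane $\PP(N)$, the sequence \eqref{pfaff} and the vanishing of $H^0(\OO(-1))$ and $H^1(\OO(-4))$ show that $V\to H^0(\OO(3))$ is injective. This says that the kernels of the nonzero forms in $N$ span $V^*$.

Suppose that $\sum_{i=1}^j\sigma_i\wedge v_i=0$, where $1\le j\le3$ and both the $\sigma_i\in N$ and the $v_i\in V$ are independent. Then $\sigma_i\wedge v_1\wedge\dots\wedge v_j=0$, so $U'=\langle v_1,\dots,v_j\rangle^\perp$ is isotropic for each $\sigma_i$. An isotropic subspace for a form of rank $6$ has dimension at most $4$, and in case of equality it contains the kernel. So $j=3$ and all the kernels lie in $U'$, a contradiction.
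\end{proof}

\begin{prop}\label{smooth12}
Let $N\subset\wedge^2V$ be a net whose nonzero elements have rank $6$. If $X_N$ is not smooth of dimension $3$ at some point $U$, then $G(3,V)\cap\PP(N\wedge V)$ contains a rational curve.
\end{prop}
\begin{proof}
The transpose of the differential of the defining section at $U$ is
$$N\otimes\wedge^2U\to U\otimes U^\perp,\qquad\sigma\otimes(u\wedge u')\mapsto u\otimes\sigma(u')-u'\otimes\sigma(u).$$
By assumption it has a kernel. If we identify $\wedge^2U$ with $U^*$, a nonzero element of the kernel becomes a nonzero linear map $U\to N$, $u\mapsto\sigma_u$, with
\begin{equation}\label{sym}
\sigma_u(u')=\sigma_{u'}(u)\quad\text{for all }u,u'\in U.
\end{equation}
The kernel of this map lies in the kernel of every $\sigma_u$. If the map had rank $1$, a nonzero form of $N$ would have corank at least $2$. If it had rank $2$, a pencil in $N$ would descend to a $6$-dimensional space, where it has a degenerate member. So $U\to N$ is an isomorphism.

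Fix $U$. Let $Z$ be the vector space of all $\sigma\in U^*\otimes\wedge^2V$ that satisfy \eqref{sym} and $\sigma_u|_U=0$ for all $u$. Let $Z^\circ\subset Z$ be the open set where the induced map $U\otimes V\to\wedge^3V$ is injective. It contains our tensor by Lemma \ref{injective}. The intersections of $G(3,V)$ with the projectivized images of these maps form a projective family over $Z^\circ$. Rational curves specialize to unions of rational curves, so it suffices to treat a general $\sigma\in Z$.

The rule $(u,u')\mapsto\sigma_u(u')$ is then a general symmetric bilinear map $U\times U\to U^\perp$. A general $\PP^3$ in the $\PP^5$ of symmetric bilinear forms on $U$ is spanned by four general points of the Veronese surface. So this map equals $\sum_{i=1}^4\ell_i\otimes\ell_i\otimes e_i$, where the $e_i$ form a basis of $U^\perp$ and any three of the $\ell_i\in U^*$ are independent. After rescaling we have $\sum\ell_i=0$. For each splitting $v\colon U^*\to V$ of the projection $V\to U^*$ we may now write
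$$\sigma=\sum_i\ell_i\otimes(v(\ell_i)\wedge e_i)+\sum_{i<j}b_{ij}\otimes(e_i\wedge e_j),\qquad b_{ij}\in U^*.$$
Applying $v$ to the first factor and taking the wedge product, we obtain
$$\theta(v)=\sum_{i<j}v(b_{ij})\wedge e_i\wedge e_j\in N\wedge V.$$

If we replace $v(\ell_i)$ by $v(\ell_i)-\sum_jc_{ij}e_j$, then $b_{ij}$ is replaced by $b_{ij}-c_{ij}\ell_i+c_{ji}\ell_j$. The $c_{ij}$ with $i\ne j$ are arbitrary, because the conditions $\sum_ic_{ij}=0$ can be met by the choice of the $c_{jj}$. Write $[\cdot,\cdot,\cdot]$ for a determinant on $U^*$. The numbers $\beta_{ij}=[b_{ij},\ell_i,\ell_j]$ do not depend on $v$, and they are nonzero for general $\sigma$. For every $\tau\in U^*$ outside the planes $\langle\ell_i,\ell_j\rangle$ there is a unique splitting $v$ for which all $b_{ij}$ are multiples of $\tau$. For this splitting
$$\theta(v)=v(\tau)\wedge\sum_{i<j}\frac{\beta_{ij}}{[\tau,\ell_i,\ell_j]}\,e_i\wedge e_j.$$
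This nonzero trivector is decomposable as soon as
\begin{equation}\label{conic}
\beta_{12}\beta_{34}P_2P_3-\beta_{13}\beta_{24}P_1P_3+\beta_{14}\beta_{23}P_1P_2=0,
\end{equation}
where $P_1=[\tau,\ell_1,\ell_2][\tau,\ell_3,\ell_4]$, $P_2=[\tau,\ell_1,\ell_3][\tau,\ell_2,\ell_4]$ and $P_3=[\tau,\ell_1,\ell_4][\tau,\ell_2,\ell_3]$.

The $P_i$ define the three singular conics through the four points $[\ell_i]\in\PP(U^*)$, and $P_1-P_2+P_3=0$. So \eqref{conic} is a quadratic equation for the parameter of this pencil of conics, and no singular member is a root. It therefore holds along a smooth conic of the pencil. An open part of this conic maps to $G(3,V)\cap\PP(N\wedge V)$. The map is not constant, since the subspace attached to $\tau$ has image $\langle\tau\rangle$ in $U^*$.
\end{proof}

\begin{rem}
With Lemma \ref{schubert} this shows that, for a net of constant rank $6$, the scheme $X_N$ is a smooth threefold if and only if $N\wedge V$ contains no nonzero decomposable trivector. The latter condition goes back to Mukai \cite{Mu2}.
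\end{rem}

\section{The bundles}
In this section and the next, $C$ is a Brill--Noether general curve with canonical bundle $K$, the bundle $E$ is a Mukai bundle on $C$, and $V=H^0(E)$.

We call a line bundle $L$ \emph{extremal} if $h^0(L)=r$ and $h^1(L)=s$. Its degree is $6$ for $g=10$ and $10$ for $g=12$. Both $L$ and $KL^{-1}$ are base point free, since removing a base point increases $h^0h^1$. We define a bundle $G_L$ of rank $r-1$ by
$$0\longrightarrow G_L^*\longrightarrow H^0(L)\otimes\OO\longrightarrow L\longrightarrow0.$$
It is globally generated, has at least $r$ sections, and has no trivial quotient.

A \emph{subpencil} of a bundle is a line subbundle with two independent sections. If a bundle $G$ of rank $2$ has no subpencil, then the kernel of $\wedge^2H^0(G)\to H^0(\det G)$ contains no nonzero decomposable vector. Hence
\begin{equation}\label{pencil}
h^0(\det G)\ge2h^0(G)-3.
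\end{equation}

\begin{lemm}\label{structure}
The following hold.
\begin{enumerate}
\item If $g=12$, then $E$ has no subpencil.
\item Let $G\subset E$ be a subbundle of rank $r-1$ with $h^0(G)\ge r$. Then $h^0(G)=r$, the line bundle $L=\det G$ is extremal, $G\simeq G_L$, and
$$0\longrightarrow G\longrightarrow E\longrightarrow KL^{-1}\longrightarrow0$$
is exact on global sections.
\item Such a subbundle exists, $h^0(E)=7$, and $E$ is globally generated.
\end{enumerate}
\end{lemm}
\begin{proof}
(1) A subpencil $A$ has degree at most $7$ by semistability, so $\deg A=7$ and $h^0(A)=2$. Then $h^0(E/A)\ge5$ and $h^0(\det(E/A))=6$. By \eqref{pencil} the bundle $E/A$ has a subpencil $A'$. The quotient $Q=(E/A)/A'$ has degree at least $8$ by semistability. Thus $\deg A'=7$, $h^0(A')=2$, $\deg Q=8$ and $h^0(Q)\ge3$, which is impossible on $C$.

(2) We have $h^0(G)+h^1(L)\ge h^0(E)\ge7$. If $g=10$, then $G=L$ has degree at most $9$, so $2\le h^0(L)\le h^1(L)$. As the product is at most $10$, the bundle $L$ is extremal.

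If $g=12$, then $\deg L\le14$, so $h^1(L)\ge h^0(L)-3$. Moreover \eqref{pencil} applies by (1). If $h^0(G)\ge4$, these inequalities force $h^0(L)=5$, $h^1(L)=2$ and $h^0(G)=4$, against $h^0(G)+h^1(L)\ge7$. So $h^0(G)=3$, $h^0(L)\ge3$ and $h^1(L)\ge4$, and $L$ is extremal. By (1) the map
\begin{equation}\label{wedge}
\wedge^2H^0(G)\longrightarrow H^0(L)
\end{equation}
is injective, hence bijective. Since $L$ is base point free, $G$ is globally generated and isomorphic to $G_L$.

In both cases $h^0(G)+h^1(L)=7$. So $h^0(E)=7$ and the sequence is exact on sections.

(3) The set $T$ is cut out by $g$ hyperplanes in $G(r,V)$, which has dimension at least $rs=g$. So $T$ is nonempty. Any $W\in T$ consists of sections of a subbundle of rank $r-1$, and the rest follows from (2).
\end{proof}

In particular each $W\in T$ generates a subbundle of rank $r-1$ and is its full space of sections.

\begin{lemm}\label{hom}
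For every extremal $L$ the space $\Hom(E,KL^{-1})$ has dimension one. Its generator is surjective with kernel isomorphic to $G_L$, and $G_L$ is simple.
\end{lemm}
\begin{proof}
The kernel of a nonzero map $E\to KL^{-1}$ has at least $7-s=r$ sections. By Lemma \ref{structure} its degree is $\deg L$. So the map is surjective and its kernel is $G_L$.

A nonzero map $G_L\to E$ is injective. This is clear for $r=2$, and for $r=3$ an image of rank one would give a subpencil. By Lemma \ref{structure} the saturation of the image has degree $\deg L$. So the image is a subbundle with quotient $KL^{-1}$.

Tensoring the sequence that defines $G_L$ with $E$ and using Serre duality, we get
$$\dim\Hom(G_L,E)+\dim\Hom(E,KL^{-1})\ge7r-\chi(E\otimes L)=2.$$
Hence $\Hom(E,KL^{-1})\ne0$ and $G_L$ embeds in $E$. It follows that all nonzero endomorphisms of $G_L$ are injective, so $G_L$ is simple.

Suppose that $\Hom(E,KL^{-1})$ contains a pencil. All its members are surjective, so $E$ surjects onto $(KL^{-1})^{\oplus2}$. For $g=10$ the degrees forbid this. For $g=12$, let $\mathcal G$ be the kernel of the universal map $E\boxtimes\OO\to KL^{-1}\boxtimes\OO(1)$ on $C\times\PP^1$. Its direct image on $\PP^1$ is the kernel $\mathcal W$ of a surjection $V\otimes\OO\to H^0(KL^{-1})\otimes\OO(1)$. So $\mathcal W$ has rank $3$ and degree $-4$. But $\det\mathcal G=L\boxtimes\OO(-1)$, and \eqref{wedge} gives $\wedge^2\mathcal W\simeq H^0(L)\otimes\OO(-1)$. These two bundles have degrees $-8$ and $-3$, a contradiction.
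\end{proof}

\begin{proof}[Proof of Proposition \ref{rational}]
A map $\PP^1\to T$ gives a family of subbundles of $E$. Their determinant $L$ is constant, because the Jacobian contains no rational curve. By Lemma \ref{hom} the subbundle is constant, and so is its space of sections.
\end{proof}

\section{The embedding}
By Lemma \ref{structure} the bundle $E$ defines a morphism $\varphi\colon C\to G(r,V^*)$ with $\dim V=7$ and $\varphi^*\OO(1)=K$. In this section we show that it embeds $C$ as a linear section of a Mukai variety. Let $\Lambda$ be the kernel of $\wedge^rV\to H^0(K)$, so that $T=G(r,V)\cap\PP(\Lambda)$.

\subsection{Genus ten}
Let $\Omega$ be the kernel of the contraction map $\wedge^3V\to H^0(C,M\otimes K)$. It consists of the trivectors $\omega$ with $\omega(U,U,\cdot)=0$ for all $U\in\varphi(C)$. For $\omega\in\Omega$, every contraction $\iota_f\omega$ lies in $\Lambda$.

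\begin{lemm}\label{trivector}
The space $\Omega$ is nonzero, and its nonzero elements are nondegenerate.
\end{lemm}
\begin{proof}
Let $L\subset E$ be as in Lemma \ref{structure} and put $B=KL^{-1}$. Since $C$ has no $g^2_8$, the bundle $B$ embeds $C$ in $\PP^4$. This smooth curve is not strange \cite[thm IV.3.9]{Ha}, so its general hyperplane section consists of distinct points in linearly general position \cite[lem 1.1]{Ra}. If $D=x_1+x_2+x_3$ is the sum of three of them, then $B(-D)$ is a base point free pencil. Let $M_B$ be the kernel of $H^0(B)\otimes\OO\to B$. We have exact sequences
$$0\to L^{-1}\to M\to M_B\to0,\qquad0\to B^{-1}(D)\to M_B\to\bigoplus_{i=1}^3\OO(-x_i)\to0.$$
Thus $h^0(M^*)\le2+2+3$. By Riemann--Roch $h^0(M\otimes K)=27+h^0(M^*)\le34$. As $\wedge^3V$ has dimension $35$, we get $\Omega\ne0$.

By the classification of Cohen and Helminck \cite{CH}, which is valid in every characteristic, a nonzero degenerate trivector is equivalent to one of
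\begin{gather*}
e_{123},\qquad e_{123}+e_{145},\qquad e_{123}+e_{456},\qquad e_{162}+e_{243}+e_{135},\\
e_{123}+e_{456}+e_{147},\qquad e_{123}+e_{145}+e_{167},\\
e_{152}+e_{174}+e_{163}+e_{243},\qquad e_{146}+e_{157}+e_{245}+e_{367}.
\end{gather*}
In the first seven cases $e_{12}$ and $e_{13}$ are contractions, and they span a line in $G(2,V)$. In the last case $e_{45}$, $e_{67}$ and $e_{46}+e_{57}$ are contractions, and their span meets $G(2,V)$ in a conic. So a nonzero degenerate element of $\Omega$ would give a rational curve in $T$, against Proposition \ref{rational}.
\end{proof}

For $x\in C$ we have $M_x=H^0(E(-x))$. The wedge product gives a map
$$\lambda_x\colon\wedge^2M_x\longrightarrow H^0(K(-2x))$$
between spaces of dimensions $10$ and $8$.

\begin{lemm}\label{tangent}
The map $\lambda_x$ is surjective for general $x$.
\end{lemm}
\begin{proof}
A subspace $W\in T$ generates a line subbundle, so it is not contained in $M_x$. Hence $\PP(\ker\lambda_x)$ does not meet $G(2,M_x)$, which has codimension $3$ in $\PP^9$. So $\dim\ker\lambda_x\le3$ for every $x$. If the lemma fails, the kernels form a subbundle $\mathcal N\subset\wedge^2M$ of rank $3$ whose nonzero vectors have rank $4$. Lemma \ref{slope} gives $5\deg\mathcal N=6\deg M=-108$, which is impossible.
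\end{proof}

\begin{proof}[Proof of existence in Theorem \ref{main} for $g=10$]
The spaces $H^0(K(-2x))$ for general $x$ span $H^0(K)$. By Lemma \ref{tangent} the map $\wedge^2V\to H^0(K)$ is onto. So $\varphi$ is the canonical embedding and $\dim\Lambda=11$. By Lemma \ref{trivector} the curve lies in a Mukai variety $X=X_\omega$.

An element of $\wedge^2V$ vanishes to order two at $\varphi(x)$ on the Grassmannian exactly when it lies in $\wedge^2M_x$. The conormal space of $C$ in the Grassmannian has dimension $9$. So the differentials of the elements of $\Lambda$ span this space at $x$ if and only if $\dim\ker\lambda_x=2$. This holds for general $x$. We may therefore choose a $4$-dimensional subspace $\Lambda'\subset\Lambda$ such that
$$\Lambda'\otimes\OO_C\longrightarrow N^*_{C/X}\otimes K$$
is generically an isomorphism. By adjunction $\det N_{C/X}=K^4$. Both bundles thus have degree $0$, and the map is an isomorphism everywhere.

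It follows that $C$ is a reduced connected component of the zero scheme of $\Lambda'$ in $X$. By B\'ezout's inequality the degrees of the irreducible components of this scheme add up to at most $\deg X=18=\deg C$. So there is no other component.
\end{proof}

The contractions of $\omega$ generate the twisted conormal bundle of $X$, so we now know that $\dim\ker\lambda_x=2$ for every $x$. By Lemma \ref{smooth10}, each nonzero $\omega\in\Omega$ defines an isomorphism $f\mapsto\iota_f\omega$ from $E_x^*$ to $\ker\lambda_x$. A pencil of such maps would have a singular member. Hence $\dim\Omega=1$, and we have an exact sequence
\begin{equation}\label{sequence}
0\longrightarrow E_x^*\otimes\Omega\longrightarrow\wedge^2M_x\longrightarrow H^0(K(-2x))\longrightarrow0.
\end{equation}

\subsection{Genus twelve}
Let $N$ be the kernel of $\wedge^2V\to H^0(C,\wedge^2E)$.

\begin{lemm}\label{net}
The space $N$ has dimension $3$, its nonzero elements have rank $6$, and $X_N$ is a Mukai variety containing $\varphi(C)$.
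\end{lemm}
\begin{proof}
Since $h^0(\wedge^2E)=h^1(E)=18$, we have $\dim N\ge3$. An element of rank $2$ would give a subpencil. If an element $v_1\wedge v_2+v_3\wedge v_4$ of rank $4$ were in $N$, the four sections $v_i$ would generate a subsheaf of rank $2$. Both are excluded by Lemma \ref{structure}. The forms of rank at most $4$ have codimension $3$, so $\dim N=3$. By construction $\varphi(C)\subset X_N$ and $N\wedge V\subset\Lambda$. We conclude by Propositions \ref{smooth12} and \ref{rational}.
\end{proof}

\begin{proof}[Proof of existence in Theorem \ref{main} for $g=12$]
Let $\Gamma$ be the normalization of $\varphi(C)$, and let $m$ be the degree of $C\to\Gamma$. The bundle $E$ descends to $\Gamma$ with its sections. So do the subbundle generated by a given $W\in T$ and the quotient by this subbundle. On $C$ they have degrees $10$ and $12$, so $m\le2$. If $m=2$, then $\Gamma$ has a $g^3_6$. By Riemann--Roch and Clifford's theorem, $\Gamma$ is then hyperelliptic or of genus at most $4$. It has a pencil of degree at most $3$, so $C$ has one of degree at most $6$, a contradiction. Thus $m=1$ and $\varphi(C)$ has degree $22$.

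As $h^0(\OO_{X_N}(1))\ge14$ and $h^0(K)=12$, two distinct members of $|H|$ contain $\varphi(C)$. They are integral by Lemma \ref{invariants}. Their intersection is therefore a Cohen--Macaulay curve of degree $22$ and arithmetic genus $12$. It equals $\varphi(C)$ because the degrees agree, and $C\to\varphi(C)$ is an isomorphism because the genera agree.
\end{proof}

\section{Curve sections and uniqueness}
We now start from a Mukai variety $X\subset G(r,V^*)$ of dimension $n$ and a curve $C\subset X$ that is a linear section. It is connected of genus $g$, with $K=\OO_C(1)$.

The blowup $Y$ of $X$ along $C$ maps to $\PP^{n-2}$. Let $S$ be the generic fiber, over the function field $\kappa$ of $\PP^{n-2}$. It is a regular integral surface with trivial dualizing sheaf and $\chi(\OO_S)=2$, and it contains $C_\kappa$ as a member of $|H|$. Since $S$ has $\kappa$-points, $H^0(\OO_S)=\kappa$, and so $H^1(\OO_S)=0$. Every divisor on $S$ is restricted from $Y$, and the exceptional divisor restricts to $C_\kappa$. By Lemma \ref{invariants}, the degree of every divisor on $S$ is a multiple of $2g-2$.

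The next proof is Lazarsfeld's argument \cite{Laz} over the field $\kappa$. The idea of using the generic fiber, and of bounding the endomorphism algebra by the rank, is taken from \cite{Ta,KT}.

\begin{lemm}\label{BN}
The curve $C$ is Brill--Noether general.
\end{lemm}
\begin{proof}
Choose a line bundle $L$ for which the product of $a=h^0(L)$ and $b=h^1(L)$ is maximal, with $a\le b$. Suppose that $ab>g$. Then $a\ge2$, and $L$ and $KL^{-1}$ are base point free. Let $F$ be the dual of the kernel of $H^0(L)\otimes\OO_S\to L$. It is a bundle of rank $a$ with $c_1=H$, $c_2=\deg L$ and $H^0(F^*)=0$, and it fits in
$$0\longrightarrow H^0(L)^*\otimes\OO_S\longrightarrow F\longrightarrow KL^{-1}\longrightarrow0.$$
So $F$ is globally generated and $h^0(F)=a+b$.

By \eqref{trivial} every nonzero torsion free quotient of $F$ has degree at least $2g-2=\deg F$. For a nonzero endomorphism of rank less than $a$, the image and the cokernel modulo torsion would be two such quotients with total degree at most $\deg F$. Hence $\operatorname{End}F$ is a division algebra. It acts on $H^0(F)$ and on the fiber at a $\kappa$-point, so its dimension $m$ divides $a$ and $b$. Riemann--Roch and Serre duality give
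$$2m\ge\chi(F\otimes F^*)=2(ab-g+1).$$
Thus $2\le ab-g+1\le m\le a$, and $a(b-1)\le g-1\le11$. This excludes $a\ge4$. If $a=3$, then $m=3$ divides $b$, so $b=3$ and $ab<g$. If $a=2$, then $2b\le g$ because $g$ is even. Both contradict $ab>g$.
\end{proof}

\begin{lemm}\label{restriction}
The bundle $E|_C$ is a Mukai bundle, and $V=H^0(E|_C)$. Moreover $h^0(\OO_X(1))=14$, and $H^0(\OO_X(1))\to H^0(K)$ is onto.
\end{lemm}
\begin{proof}
A nonzero section of $\OO_X(1)$ cannot vanish doubly along $C$, since it would give a nonzero section of $\OO_S(-1)$. As $N^*_{C/X}(1)$ is trivial of rank $n-1$, the sections vanishing on $C$ form a space of dimension $n-1$. Each nonzero one has nonzero differential at every point of $C$. Since $g+n-1=14$, the last two assertions follow from Lemma \ref{invariants}.

Fix $x\in C$. If $W\to E_x$ has rank at most $r-2$, then $\det W$ vanishes doubly at $x$. With Lemma \ref{schubert} we obtain:
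\begin{equation}\label{P}
\text{if $W\in G(r,V)$ and $\dim(W\cap M_x)\ge2$, then $\det W\ne0$ on $C$.}
\end{equation}
A vector of $V$ that vanishes on $C$ lies in such a $W$. So $V\to H^0(E|_C)$ is injective.

Let $Q$ be a quotient line bundle of $E|_C$ of degree less than $(2g-2)/r$. By Lemma \ref{BN} we have $h^0(Q)\le2$. So a $5$-dimensional subspace of $V$ consists of sections of the kernel, which has rank $r-1$. At least $6-r\ge r$ independent ones vanish at $x$, against \eqref{P}. This proves semistability for $g=10$.

For $g=12$ it remains to exclude a quotient bundle $G$ of rank $2$ and degree at most $14$. If two independent vectors of $V$ mapped to zero in $H^0(G)$, then together with a further vector of $M_x$ they would violate \eqref{P}. So $h^0(G)\ge6$, while $h^0(\det G)\le5$ by Lemma \ref{BN}. By \eqref{pencil} the bundle $G$ has a subpencil, of degree at least $7$. The quotient has degree at most $7$, which we have just excluded.

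Finally $h^0(E|_C)=7$ by Lemma \ref{structure}.
\end{proof}

These two lemmas prove that the conditions of Theorem \ref{main} are necessary. For the uniqueness we use Langton's theorem \cite{La}: a semistable bundle on the generic fiber of a smooth projective curve over a discrete valuation ring extends to a bundle with semistable special fiber.

\begin{proof}[Proof of uniqueness in Theorem \ref{main}]
Suppose that a Brill--Noether general curve $C$ has two nonisomorphic Mukai bundles, and fix an extremal $L$. By Lemmas \ref{hom} and \ref{structure}, both are nonsplit extensions of $KL^{-1}$ by $G_L$ with zero coboundary map. Their classes span a line $\PP^1$ of such extensions, whose general member is a Mukai bundle. By Langton's theorem and semicontinuity, there is a family $\mathcal E$ of Mukai bundles on $C\times\PP^1$ that agrees with these extensions over a dense open subset of $\PP^1$. By Lemma \ref{hom} and base change we may twist $\mathcal E$ so that it fits in
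$$0\longrightarrow G_L\boxtimes\OO(d)\longrightarrow\mathcal E\longrightarrow KL^{-1}\boxtimes\OO\longrightarrow0.$$
No fiber splits, so the extension classes define a subbundle
$$\OO(-d)\subset\operatorname{Ext}^1(KL^{-1},G_L)\otimes\OO.$$
It agrees generically with the tautological bundle of our line, so $d=1$. The direct image $\mathcal V$ of $\mathcal E$ on $\PP^1$ thus has rank $7$ and degree $h^0(G_L)=r$.

If $g=12$, the nets of Lemma \ref{net} form a subbundle $\mathcal N\subset\wedge^2\mathcal V$. Lemma \ref{slope} gives $7\deg\mathcal N=18$, which is impossible.

If $g=10$, fix $x\in C$. The bundles $\mathcal E_x$ and $\mathcal M_x=\ker(\mathcal V\to\mathcal E_x)$ on $\PP^1$ both have degree $1$, and $\det\mathcal E=K\boxtimes\OO(1)$. The spaces $\Omega$ form a line subbundle of $\wedge^3\mathcal V$, and \eqref{sequence} becomes
$$0\longrightarrow\mathcal E_x^*\otimes\Omega\longrightarrow\wedge^2\mathcal M_x\longrightarrow H^0(K(-2x))\otimes\OO(1)\longrightarrow0.$$
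Taking degrees we find $2\deg\Omega-1=4-8$, which is again impossible.

So the Mukai bundle is unique. By Lemma \ref{restriction}, whenever $C$ is a linear section, its map to $G(r,V^*)$ is the one defined by all sections of this bundle. The trivector then spans $\Omega$, and the net is the one of Lemma \ref{net}. Hence an isomorphism of curve sections is induced by a linear isomorphism of the spaces $V$ that identifies the Mukai varieties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{quadric}]
The bundle $A$ is extremal. Put $B=KA^{-1}$. Both $S^2H^0(B)$ and $H^0(B^2)$ have dimension $15$. So the curve lies on a quadric if and only if the multiplication map between them is not onto. By Serre duality this holds if and only if there is a nonsplit extension $0\to A\to E\to B\to0$ with $h^0(E)=7$.

By Lemma \ref{hom} a Mukai bundle is such an extension. Conversely, suppose that such an $E$ has a quotient line bundle $Q$ of degree at most $8$. Then $h^0(Q)\le2$. The kernel $KQ^{-1}$ has at least $5$ sections, so $\deg Q\le6$. The map $A\to Q$ is nonzero, since $\deg B>\deg Q$. It is therefore an isomorphism and the extension splits, a contradiction. So $E$ is a Mukai bundle.
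\end{proof}

\section{The K3 locus}
In this section $R$ is a complete discrete valuation ring with residue field $k$, which we freely replace by finite extensions. The index $\eta$ denotes the generic fiber.

\begin{lemm}\label{limit}
Let $\mathcal C$ be a smooth projective curve of genus $g$ over $R$. Assume that its geometric generic fiber is a linear section of a Mukai variety and that its special fiber $C$ is Brill--Noether general. Then $\mathcal C$ embeds in a smooth family $\mathcal X\subset\PP^{13}_R$ of Mukai varieties, as a linear section in both fibers.
\end{lemm}
\begin{proof}
By Langton's theorem and semicontinuity, the Mukai bundle of $\mathcal C_\eta$ extends to a bundle whose special fiber is a Mukai bundle. Both fibers have $h^0=7$, so the sections form a free module $\mathcal V$ that commutes with base change. Take the saturation of $\Omega_\eta$ in $\wedge^3\mathcal V$, or of $N_\eta$ in $\wedge^2\mathcal V$. Its special fiber is contained in the space $\Omega$ or $N$ of $C$, and has the same dimension. By section 4 its zero scheme $\mathcal X$ has Mukai varieties as fibers and contains the fibers of $\mathcal C$ as linear sections. By Lemma \ref{restriction} the bundle $\OO(1)$ embeds $\mathcal X$ in $\PP^{13}_R$.
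\end{proof}

Recall that in characteristic zero the moduli space of primitively polarized K3 surfaces of genus $g$ is irreducible, and that its general member is a linear section of a Mukai variety \cite{Mu1,Mu2}. Note also that a polarization $H$ of genus $10$ or $12$ is primitive if $|H|$ contains a Brill--Noether general curve. Otherwise $g=10$ and $H=3D$, and $D$ cuts out a $g^2_6$.

\begin{proof}[Proof of Corollary \ref{locus}]
If $[C]\in\mathcal K_g$, then $C$ is a specialization of linear sections, and Lemma \ref{limit} applies. If $C$ is a linear section, a general surface section through $C$ is smooth along $C$, and is smooth elsewhere by Bertini's theorem. It is a primitively polarized K3 surface, so $[C]\in\mathcal K_g$.

The Wahl map of a curve section of a K3 surface is not surjective \cite{Wa}. Conversely, a curve of genus $10$ with nonsurjective Wahl map lies in $\mathcal K_{10}$ by \cite{CU}, see \cite[thm 1.7]{FP}. By \cite{ABS}, a Petri general curve of genus at least $12$ with nonsurjective Wahl map is a hyperplane section of a polarized K3 surface or of a limit of such surfaces. In genus $12$ it therefore lies in $\mathcal K_{12}$.
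\end{proof}

\begin{lemm}\label{limitK3}
Let $(\mathcal S,\mathcal H)$ be a family of polarized K3 surfaces of genus $g$ over $R$. Let $\mathcal C\in|\mathcal H|$ be smooth over $R$ with Brill--Noether general special fiber $C$. If the geometric generic fiber of $\mathcal S$ is a linear section of a Mukai variety, then so is the special fiber $S$.
\end{lemm}
\begin{proof}
The curve $\mathcal C_\eta$ is a linear section, so we may take $\mathcal X$ as in Lemma \ref{limit}, with special fiber $X$. By the uniqueness in Theorem \ref{main}, the embedding of $\mathcal C_\eta$ in $\mathcal X_\eta$ extends to an embedding of $\mathcal S_\eta$ as a linear section. Let $\PP^g_R$ be the closure of the span of $\mathcal S_\eta$, and put $\mathcal S'=\mathcal X\cap\PP^g_R$. Choose coordinates $y_0$ and $y=(y_1,\dots,y_g)$ such that $\mathcal C$ spans the hyperplane $y_0=0$. This hyperplane cuts $\mathcal S'$ in $\mathcal C$. So the special fiber $S'$ is a complete intersection surface in $X$, and $\mathcal S'$ is flat over $R$.

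Choose a basis $x_0$, $x=(x_1,\dots,x_g)$ of $H^0(\mathcal S,\mathcal H)$ such that $x_0$ defines $\mathcal C$ and $x=y$ on $\mathcal C$. On $\mathcal S_\eta=\mathcal S'_\eta$ we have
$$y_0=cx_0,\qquad y=x+bx_0,$$
where the scalar $c\ne0$ and the entries of the vector $b$ lie in the fraction field of $R$. Let $|\cdot|$ denote the absolute value of this field and the associated maximum norm. We claim that $|c|=1$ and $|b|\le1$.

Let $F=F_0(y)+y_0F_1(y)+\cdots$ be a homogeneous equation of $\mathcal S'$ with coefficients in $R$. The reductions of the forms $F_0$ define $C\subset\PP^{g-1}$ as a scheme. On $\mathcal S$ we have $F_0(x)=x_0\psi$, for a section $\psi$ of a power of $\mathcal H$ defined over $R$. Expanding $F$ to first order along $\mathcal C$, we obtain on $\mathcal C_\eta$ the identity
$$\sum_ib_i\frac{\partial F_0}{\partial y_i}=-\psi-cF_1.$$
If $|b|>\max(1,|c|)$, we divide by the largest entry of $b$ and reduce. This gives a point that lies on every tangent line of $C$, which is impossible by \cite[thm IV.3.9]{Ha}. So $|b|\le\max(1,|c|)$.

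If $|c|<1$, the equations $F$ reduce to $F_0(x+\bar bx_0)=0$ on $S$. So $x+\bar bx_0$ defines a dominant rational map from the K3 surface $S$ to $C$, which is impossible. If $|c|>1$, we argue in the same way with the equations of the image of $\mathcal S$, using $x_0=y_0/c$ and $x=y-(b/c)y_0$. We find that $S'$ is supported on a cone over $C$. The vertex of this cone has embedding dimension $g>\dim X$, against the smoothness of $X$. This proves the claim.

The system $|H|$ thus defines a finite map $\pi\colon S\to S'$. Its image contains $C$ in a hyperplane section, so it has degree at least $2g-2$. Hence $S'$ is integral and $\pi$ is its normalization. Both dualizing sheaves are trivial, so the conductor $\pi_*\omega_S\subset\omega_{S'}=\OO_{S'}$ has a nonzero global section. It is therefore the unit ideal, and $\pi$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{K3}]
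If $S$ is a linear section, its general hyperplane section is smooth, and it is Brill--Noether general by Lemma \ref{BN}.

Conversely, let $C\in|H|$ be smooth and Brill--Noether general. As $H^1(S,H)=0$, the curve extends to every deformation of $(S,H)$ over $R$. In characteristic zero we choose a deformation whose generic fiber is a linear section, and apply Lemma \ref{limitK3}. In positive characteristic $(S,H)$ lifts to characteristic zero over a finite extension of the Witt vectors \cite{De}. The lifted curve is Brill--Noether general by semicontinuity. So the lifted surface is a linear section by the first case, and we apply Lemma \ref{limitK3} once more.
\end{proof}

\begin{thebibliography}{BKM}
\bibitem[ABS]{ABS} E. Arbarello, A. Bruno, E. Sernesi, \emph{On hyperplane sections of K3 surfaces}, Algebr. Geom. 4 (2017), 562--596.
\bibitem[BKM]{BKM} A. Bayer, A. Kuznetsov, E. Macr\`i, \emph{Mukai models of Fano varieties}, J. Reine Angew. Math. 836 (2026), 111--162.
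\bibitem[CH]{CH} A. M. Cohen, A. G. Helminck, \emph{Trilinear alternating forms on a vector space of dimension 7}, Comm. Algebra 16 (1988), 1--25.
\bibitem[CU]{CU} F. Cukierman, D. Ulmer, \emph{Curves of genus ten on K3 surfaces}, Compositio Math. 89 (1993), 81--90.
\bibitem[De]{De} P. Deligne, \emph{Rel\`evement des surfaces K3 en caract\'eristique nulle}, Lecture Notes in Math. 868, Springer, 1981, 58--79.
\bibitem[FP]{FP} G. Farkas, M. Popa, \emph{Effective divisors on $\overline{\mathcal M}_g$, curves on K3 surfaces, and the slope conjecture}, J. Algebraic Geom. 14 (2005), 241--267.
\bibitem[Ha]{Ha} R. Hartshorne, \emph{Algebraic geometry}, Springer, 1977.
\bibitem[KT]{KT} A. Kanemitsu, H. Tanaka, \emph{Prime Fano threefolds in positive characteristic}, arXiv:2608.21263.
\bibitem[La]{La} S. G. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975), 88--110.
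\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Brill--Noether--Petri without degenerations}, J. Differential Geom. 23 (1986), 299--307.
\bibitem[Mu1]{Mu1} S. Mukai, \emph{Curves, K3 surfaces and Fano 3-folds of genus $\le10$}, Algebraic geometry and commutative algebra, Vol. I, Kinokuniya, 1988, 357--377.
\bibitem[Mu2]{Mu2} S. Mukai, \emph{Fano 3-folds}, Complex projective geometry, London Math. Soc. Lecture Note Ser. 179, 1992, 255--263.
\bibitem[Mu3]{Mu3} S. Mukai, \emph{Curves and Grassmannians}, Algebraic geometry and related topics (Inchon, 1992), International Press, 1993, 19--40.
\bibitem[Mu4]{Mu4} S. Mukai, \emph{Curves and symmetric spaces, I}, Amer. J. Math. 117 (1995), 1627--1644.
\bibitem[Mu5]{Mu5} S. Mukai, \emph{Curves and symmetric spaces, II}, Ann. of Math. 172 (2010), 1539--1558.
\bibitem[Mu6]{Mu6} S. Mukai, \emph{Uniruledness of $M_{11}$, and prime Fano 3-folds $V_{22}$ of genus 12}, lecture abstract, February 2021, available on the author's web page at RIMS, Kyoto.
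\bibitem[Ra]{Ra} J. Rathmann, \emph{The uniform position principle for curves in characteristic $p$}, Math. Ann. 276 (1987), 565--579.
\bibitem[Sh]{Sh} I. Shatova, \emph{Brill--Noether generality of curves and K3 surfaces}, arXiv:2601.14709.
\bibitem[Ta]{Ta} H. Tanaka, \emph{Mukai bundles and Brill--Noether generality for prime Fano threefolds in positive characteristic}, arXiv:2608.21260.
\bibitem[Vo]{Vo} C. Voisin, \emph{Sur l'application de Wahl des courbes satisfaisant la condition de Brill--Noether--Petri}, Acta Math. 168 (1992), 249--272.
\bibitem[Wa]{Wa} J. Wahl, \emph{The Jacobian algebra of a graded Gorenstein singularity}, Duke Math. J. 55 (1987), 843--871.
\end{thebibliography}

\end{document}
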